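\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Example}[Theorem]{Example}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem*{Problem}{Problem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Spec}{Spec}
\newcommand{\OO}{\mathcal O}
\newcommand{\X}{\mathcal X}
\newcommand{\E}{\mathcal E}
\newcommand{\J}{\mathcal J}
\newcommand{\Aff}{\mathbb A}
\newcommand{\CC}{\mathbb C}
\newcommand{\GG}{\mathbb G}
\newcommand{\PP}{\mathbb P}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\Bad}{\mathrm{Bad}}

\title{Birational Good Reduction of Nodal Degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

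\begin{document}

\begin{abstract}
Let $X$ be a smooth projective variety of even dimension over a Henselian
discretely valued field, whose residue characteristic is zero or large in terms
of the dimension.
We show that if $X$ degenerates to a variety with ordinary double points, then,
after an extension of ramification index two, $X$ is birational to an algebraic
space with good reduction.
Thus, Atiyah's simultaneous resolution of nodal surfaces has a global analog in
every even dimension, and Voisin's obstruction to smooth fillings of Lefschetz
degenerations disappears once the generic fiber may be modified.
For nodal degenerations of complex Calabi--Yau varieties, we deduce that a smooth
birational model exists after base change if and only if the monodromy is finite.
\end{abstract}

\maketitle

\section{Introduction}

Let $\OO_K$ be a Henselian discrete valuation ring, let $K$ be its fraction field,
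and assume that its residue field $k$ is perfect of characteristic $p\geq0$.
We say that a smooth projective variety $X$ over $K$ has \emph{nodal reduction}
if it is the generic fiber of a flat and projective morphism
$$
  \X\,\to\,\Spec\OO_K
$$
whose geometric special fiber has at worst ordinary double points (nodes).
This is the mildest way for a variety to degenerate. It occurs in Lefschetz pencils,
and at a general point of the discriminant of the hypersurfaces of a given degree.
We ask whether the nodes can be removed.

\subsection{Monodromy}
The first obstruction to a smooth proper model is the action of inertia on cohomology.
For Abelian varieties it is the only one, by the theorem of Serre and Tate \cite{ST}.
For a variety with nodal reduction and $p\neq2$, the action is given by the
Picard--Lefschetz formula \cite[Expos\'e XV]{SGA7}.
It is unipotent in odd dimension, and it has order at most two in even dimension.
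In the latter case, this obstruction vanishes after a quadratic extension of $K$.

\subsection{Surfaces}
In dimension two, there is no further obstruction.
This goes back to Atiyah \cite{Atiyah}, and Artin \cite{Artin} gave a treatment in
the category of algebraic spaces.

\begin{Theorem}[Atiyah, Artin]
 A surface with nodal reduction acquires, after a finite extension of $K$, a model that
 is a smooth and proper algebraic space.
\end{Theorem}

The model is a small resolution of $\X$. It differs from $\X$ only over the nodes,
so it can be constructed locally.

\subsection{The filling problem}
Whether a degeneration with trivial monodromy can be filled in by a smooth fiber was
studied by Friedman \cite{Friedman} and Morgan \cite{Morgan}.
Voisin \cite{Voisin} treated Lefschetz degenerations of even dimension at least four.
Under Hodge-theoretic hypotheses, she showed that they cannot be filled in
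by a K\"ahler manifold after any base change.
Wang \cite{Wang} found further obstructions for Calabi--Yau threefolds.

In these negative results the smooth fibers are kept fixed.
On the positive side, Koll\'ar, Laza, Sacc\`a, and Voisin \cite{KLSV} proved that a
degeneration of projective hyperk\"ahler manifolds with finite monodromy is, after base change,
\emph{bimeromorphic} to a smooth family.
For nodal degenerations, the works above leave open the birational form of the question.

\begin{Problem}
 Let $X$ be of even dimension and with nodal reduction.
 After a finite extension of $K$, is there a smooth and proper algebraic space over $\OO_K$
 whose generic fiber is birational to $X$?
\end{Problem}

\subsection{Even dimensions}
Our main result is that the answer is positive, with no hypothesis on the geometry of $X$.

\begin{Theorem}
 \label{thm: main}
 For every even $n\geq2$ there is an integer $N\geq2$ with the following property.
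 Assume that $p=0$ or $p>N$, and let $X$ be of dimension $n$ with nodal reduction $\X$.
 Then there exist a finite separable extension $L/K$ of ramification index two and
 a proper morphism of algebraic spaces
 $$
    \X'\,\to\,\X\times_{\OO_K}\OO_L
 $$
 such that
 \begin{enumerate}
  \item $\X'$ is smooth over $\OO_L$, and
  \item the induced morphisms of generic fibers and of special fibers are both birational.
 \end{enumerate}
 If $k$ is algebraically closed, then $L=K(\sqrt\pi)$ for a uniformizer $\pi$.
\end{Theorem}

We stress that the generic fiber of $\X'$, and not only the special fiber,
is constructed as an algebraic space. We do not claim that it is projective.

\subsection{A criterion}
Over the complex numbers, we complement Theorem \ref{thm: main} by an obstruction
in odd dimensions. Together they give a birational criterion of
N\'eron--Ogg--Shafarevich type.

\begin{Theorem}
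 \label{thm: criterion}
 Let $\X\to\Delta$ be a flat projective family of varieties of dimension $n\geq2$ over a disc,
 smooth outside the origin, whose central fiber has only nodes.
 Assume that some global section of $\omega_{\X/\Delta}$ is non-zero at one of the nodes.
 Then the following are equivalent.
 \begin{enumerate}
  \item The dimension $n$ is even.
  \item The monodromy on $H^n(\X_t,\QQ)$ has finite order.
  \item After a finite base change and shrinking $\Delta$, the family is bimeromorphic over
   $\Delta$ to a smooth and proper family.
 \end{enumerate}
\end{Theorem}

The hypothesis on $\omega_{\X/\Delta}$ holds for all Calabi--Yau varieties, and for all
hypersurfaces of degree at least $n+2$ in $\PP^{n+1}$, that acquire nodes.

\subsection{Organization}
In Section \ref{sec: generalities}, we collect facts on nodes and algebraic spaces.
We recall that blowing up a linear space resolves a nodal family locally,
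and we explain why this cannot be done globally.

In Section \ref{sec: local}, we replace the linear space by a complete intersection
of $2^{n/2}$ linear spaces, and we show that a suitably ordered blow-up of it still resolves the family.

In Section \ref{sec: universal}, we realize this local model inside a single modification
$\widetilde U\to U$ that depends only on $n$.
The ordering of branches is borrowed from Hironaka's non-projective threefolds.

In Section \ref{sec: position}, we map $\X$ to $U$, with prescribed behavior at the nodes
and in general position elsewhere.

In Section \ref{sec: main}, we pull back $\widetilde U$ and prove Theorem \ref{thm: main}.

Finally, Section \ref{sec: odd} treats odd dimensions and proves Theorem \ref{thm: criterion}.

\section*{Notations and Conventions}

We use the following notation.
$$
 \begin{array}{ll}
  \OO_K & \mbox{a Henselian discrete valuation ring, with uniformizer $\pi$}\\
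  K,\ k & \mbox{its fraction field and its perfect residue field}\\
  p & \mbox{the characteristic of $k$, always different from $2$}\\
  n=2m & \mbox{the dimension of $X$, even except in Section \ref{sec: odd}}
 \end{array}
$$
Varieties over $K$ are geometrically integral.
The index $i$ runs from $1$ to $m$, and $v$ abbreviates $(v_1,\dots,v_m)$.
The special fiber of $\X$ is denoted by $\X_0$.
Closures are schematic closures.

\section{Generalities}
\label{sec: generalities}

In this section, we fix coordinates at a node and state the results on algebraic spaces
that we need.

\subsection{Nodes}
\label{subsec: nodes}
Assume that $k$ is algebraically closed and let $x\in\X_0$ be a node.
By \cite[Expos\'e XV, 1.3.2]{SGA7}, the Henselization of $\X$ at $x$ is
isomorphic to that of the quadric
$$
  z^2+\sum_i v_iw_i\,=\,\gamma
$$
at the origin of its special fiber, for some $\gamma\in\pi\OO_K$.
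Units of $\OO_K$ are squares, so after adjoining $\sqrt\pi$ we may write $\gamma=\tau^2$.
With $a:=z-\tau$, the equation becomes
\begin{equation}
 \label{eq: node}
   a(a+2\tau)+\sum_i v_iw_i\,=\,0 .
\end{equation}
In particular, $a=v=w=0$ is a section of $\X\to\Spec\OO_K$ through $x$.

\begin{Example}
 \label{ex: plane}
 The following computation is classical.
 Blow up the linear space $\{a=v=0\}$ in the quadric \eqref{eq: node}.
 In the chart $v_i=ax_i$, the strict transform is $a+2\tau+\sum x_iw_i=0$.
 In the chart where $v_j$ generates the ideal, its equation can be solved for $w_j$.
 Thus, the blow-up is smooth over $\OO_K$.
\end{Example}

For $m=1$ this is Atiyah's small resolution.
For $m\geq2$ it changes the generic fiber, so its center would have to extend to a closed
subvariety of $\X$ with no other branch through $x$.
In general, there is no such subvariety: over $\CC$, the linear space meets the vanishing sphere
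transversally in one point, whereas on a very general hypersurface of large degree the
vanishing cycle is orthogonal to all algebraic cycles.
We are therefore led to centers with several branches.

\subsection{Algebraic spaces}
We use two general theorems.

\begin{Theorem}[{Conrad--Lieblich--Olsson \cite[Theorem 1.2.1]{CLO}}]
 \label{thm: nagata}
 A separated morphism of finite type between Noetherian algebraic spaces factors
 as an open immersion followed by a proper morphism.
\end{Theorem}

\begin{Theorem}[{Functorial resolution, see \cite[Theorem 3.36]{Kollar}}]
 \label{thm: resolution}
 Every reduced scheme $Y$ of finite type over $\QQ$ has a resolution of singularities
 $\widetilde Y\to Y$ that is an isomorphism over the smooth locus and whose formation commutes
 with pull-back along smooth morphisms.
\end{Theorem}

By \'etale descent, Theorem \ref{thm: resolution} also holds for algebraic spaces.
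The next lemma is the gluing principle behind Hironaka's example
\cite[Appendix B, Example 3.4.2]{Hartshorne}.

\begin{Lemma}
 \label{lem: gluing}
 Let $\Omega\to Y$ be a separated \'etale morphism of Noetherian schemes that is an isomorphism over a
 closed subscheme $Z\subset Y$.
 Let $\Omega'\to\Omega$ be proper and an isomorphism outside $Z$.
 Then there is a proper morphism of algebraic spaces $Y'\to Y$ that is an isomorphism outside $Z$
 and satisfies $Y'\times_Y\Omega\cong\Omega'$.
\end{Lemma}

\begin{proof}
The scheme $\Omega\times_Y\Omega$ is the disjoint union of the diagonal and of a part
lying over $Y\setminus Z$.
Hence, $\Omega'\to\Omega$ and the identity of $Y\setminus Z$ carry a canonical descent datum for the
\'etale covering $\{\Omega,\,Y\setminus Z\}$ of $Y$.
Such data are effective for algebraic spaces, and properness is \'etale local on the base.
\end{proof}

\section{The local model}
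\label{sec: local}

In this section, we work over $\QQ$ and modify the quadric cone
$$
  C\,:=\,\Bigl\{\,ab+\sum_i V_iW_i=0\,\Bigr\}\,\subset\,\Aff^{n+2}.
$$
The family \eqref{eq: node} is obtained from $C$ by setting $b-a=2\tau$.
Our aim is therefore to make $b-a$ a smooth function.

\subsection{An ordered blow-up}
Let $C^+\to C$ be the blow-up of the ideal
$$
   (a,\,V_1W_1,\dots,V_mW_m),
$$
and let $\E\subset\OO_{C^+}$ be the invertible ideal that it generates.
Let $D_i\to C^+$ be the blow-up of $(V_i)+\E$.
All these morphisms are isomorphisms over $\{a\neq0\}$, and we define
$$
  D\,\subset\,D_1\times_{C^+}\dots\times_{C^+}D_m
$$
to be the closure of $\{a\neq0\}$.

To describe $D$, consider the varieties
\begin{align*}
  T&:=\{(e,\rho,\varepsilon)\mid \rho_1\varepsilon_1=\dots=\rho_m\varepsilon_m=e\}
   \,\subset\,\Aff^{n+1},\\
  Q&:=\Bigl\{(\alpha,b,x,\eta)\neq0\ \Big|\ \alpha b+\sum_i x_i\eta_i=0\Bigr\}\,\subset\,\Aff^{n+2}.
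\end{align*}
The variety $Q$ is smooth and geometrically integral.
The scheme $T$ is flat over the $e$-line and is a torus where $e\neq0$, so it is geometrically integral, too.
Let $\widehat D\subset T\times Q$ be the open subset where
$$
  (\alpha,x_1\eta_1,\dots,x_m\eta_m)\neq0\quad\mbox{ and }\quad (x_i,\varepsilon_i)\neq0\ \mbox{ for all }i.
$$

\begin{Lemma}
 \label{lem: cox}
 There is a smooth and surjective morphism $\widehat D\to D$, whose composition with
 $D\to C$ is given by
 $$
   a=e\alpha,\qquad b=b,\qquad V_i=\rho_ix_i,\qquad W_i=\varepsilon_i\eta_i .
 $$
\end{Lemma}

\begin{proof}
Let $\widehat C$ be the scheme of tuples $(b,V,W,e,\alpha,\kappa)$ with
$$
  V_iW_i=e\kappa_i,\qquad \alpha b+\sum_i\kappa_i=0,\qquad(\alpha,\kappa)\neq0 .
$$
The group $\GG_m$ acts freely on it, with weight $1$ on $\alpha,\kappa$ and weight $-1$ on $e$.
By $a=e\alpha$ and $[\alpha:\kappa]$, the quotient is a closed subscheme of $C\times\PP^m$.
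Over $\{a\neq0\}$ it is the graph of $[a:V_1W_1:\dots:V_mW_m]$.
Thus, $C^+$ is the closure of $\{a\neq0\}$ in $\widehat C/\GG_m$, and $\E$ is generated by $e$.

For each $i$, the functions $(V_i,W_i,e,\kappa_i)$ map $\widehat C$ to the
threefold $\{VW=e\kappa\}$.
The blow-up of the ideal $(V,e)$ on this threefold is the quotient of
$\{(\rho,\eta,x,\varepsilon)\mid(x,\varepsilon)\neq0\}$ by a free $\GG_m$-action, via
$$
  V=\rho x,\qquad e=\rho\varepsilon,\qquad W=\varepsilon\eta,\qquad \kappa=x\eta .
$$
Pulling these $m$ blow-ups back to $\widehat C$ and taking their fiber product, we obtain
exactly $\widehat D/\GG_m^m$.
The blow-up of a pulled-back ideal is the strict transform of the original blow-up.
Therefore, $D\times_{\widehat C/\GG_m}\widehat C$ is the closure of $\{a\neq0\}$ in $\widehat D/\GG_m^m$.
Since $\widehat D$ is integral, this closure is all of $\widehat D/\GG_m^m$.
Hence, $\widehat D\to D$ is a composition of $\GG_m$-torsors.
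\end{proof}

\subsection{Smoothness}
Let $\widetilde D\to D$ be the resolution of Theorem \ref{thm: resolution}.

\begin{Proposition}
 \label{prop: local}
 The function $b-a:\widetilde D\to\Aff^1$ is smooth.
\end{Proposition}

\begin{proof}
Both $\widehat D\to D$ and $\widehat D\to T$ are smooth.
By functoriality, $\widetilde D\times_D\widehat D$ is the preimage of $\widehat D$ in
$\widetilde T\times Q$.
It suffices to show that $b-e\alpha$ has no critical point there.

The vector fields
$x_i\,\partial_b-\alpha\,\partial_{\eta_i}$ and $\eta_i\,\partial_b-\alpha\,\partial_{x_i}$
are tangent to $Q$, and they send $b-e\alpha$ to $x_i$ and to $\eta_i$.
Thus, $x=\eta=0$ at a critical point.
By the definition of $\widehat D$, this forces $\alpha\neq0$ and $\varepsilon_i\neq0$ for all $i$.
Where all $\varepsilon_i$ are non-zero, $T$ is smooth with coordinates $(e,\varepsilon)$,
and $\widetilde T=T$.
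But then $\partial_e(b-e\alpha)=-\alpha\neq0$.
\end{proof}

\section{The universal modification}
\label{sec: universal}

The construction of $D$ uses only the divisors $\{a=0\}$ and $\{V_iW_i=0\}$,
together with a choice of one of the two branches of the latter along its double locus.
In this section, we replace $\{V_iW_i=0\}$ by an irreducible divisor that still admits such a choice.

\subsection{The variety $U$}
Consider $\PP^n_\ZZ\times\PP^n_\ZZ$ with homogeneous coordinates $z$ and $z'$, and over it the vector bundle
with the following fiber coordinates.
$$
 \begin{array}{c|cccc}
  \mbox{coordinate} & a,\,v_i,\,w_i & b & s & c_i,\,d_i\\ \hline
  \mbox{with values in} & \OO(1,0) & \OO(2,1) & \OO(1,1) & \OO(0,1)
 \end{array}
$$
Let $U$ be the hypersurface in its total space given by
\begin{equation}
 \label{eq: universal}
   ab+\sum_i q_i\,=\,0,\qquad\mbox{where}\quad q_i\,:=\,s\,v_iw_i+c_iv_i^3+d_iw_i^3 .
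\end{equation}
It is an integral scheme.
We write $\widehat U\to U$ for the $\GG_m^2$-torsor on which all these coordinates are functions, and we set
$$
  U^\circ:=\{s\neq0\},\qquad U^\flat:=\{(a,v,w)\neq0\}.
$$
On $U^\flat$, equation \eqref{eq: universal} can locally be solved for one of $b,c_i,d_i$.
Thus, $U^\flat$ is smooth over $\ZZ$. We denote its relative dimension by $u$.

\subsection{Separating the branches}
Let $\Omega_i\to U^\circ$ be the \'etale morphism obtained by adjoining a section $y_i$ of $\OO(1,1)$ with
\begin{equation}
 \label{eq: y}
  y_i^2-sy_i+c_id_iv_iw_i=0,\qquad y_i\neq0,\qquad 2y_i-s\neq0 .
\end{equation}
Over $Z_i:=\{v_i=w_i=0\}\subset U^\circ$, the only solution is $y_i=s$.
Hence, $\Omega_i\to U^\circ$ is an isomorphism over $Z_i$.
On $\Omega_i$, we define
$$
  V_i\,:=\,v_i+\frac{d_i}{y_i}\,w_i^2,\qquad W_i\,:=\,y_iw_i+c_iv_i^2 .
$$
Using \eqref{eq: y}, we find
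\begin{equation}
 \label{eq: factor}
   q_i=V_iW_i\qquad\mbox{and}\qquad (V_i,W_i)=(v_i,w_i)\ \mbox{ as ideals}.
\end{equation}
For the second equality, note that the matrix expressing $V_i,W_i$ through $v_i,w_i$ has
determinant $y_i-c_id_iv_iw_i/y_i=2y_i-s$.

By \eqref{eq: factor}, the functions $(a,b,V,W)$ define a morphism from
$\widehat U\times_U\Omega_1\times_U\dots\times_U\Omega_m$ to the cone $C$, now taken over $\ZZ$.
Let $\Omega$ be the open subscheme where this morphism is smooth.
It contains all points with $v=w=0$, since at such points replacing $(v,w)$ by $(V,W)$
is an \'etale change of coordinates of the ambient affine space.
We thus have two smooth morphisms
$$
   U\,\longleftarrow\,\Omega\,\longrightarrow\,C .
$$

\subsection{The modification}
To control transversality later on, we use the following notion.
Let $\nu:Y'\to Y$ be a proper morphism of smooth algebraic spaces over a field.
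A non-zero covector $\xi\in T^*_yY$ is \emph{critical} for $\nu$ if $\nu^*\xi$ vanishes at some
point of $\nu^{-1}(y)$.
The critical covectors form a closed conic subset of the complement of the zero section in $T^*Y$.

\begin{Proposition}
 \label{prop: universal}
 There is an integer $N\geq2$, depending only on $n$, such that over $S:=\Spec\ZZ[1/N!]$ there exist
 a smooth algebraic space $\widetilde U$ of relative dimension $u$, a proper morphism
 $\nu:\widetilde U\to U_S$, and a model $\widetilde D\to C_S$ of the morphism of Section \ref{sec: local},
 with the following properties.
 \begin{enumerate}
  \item The morphism $\nu$ is an isomorphism over $\{as\neq0\}$.
  \item There is an isomorphism $\widetilde U\times_U\Omega\cong\widetilde D\times_C\Omega$ over $\Omega$.
  \item The function $b-a:\widetilde D\to\Aff^1_S$ is smooth of relative dimension $n$.
  \item In every geometric fiber over $S$, the critical covectors of $\nu$ over $U^\flat$ form a set
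   of dimension at most $u$.
 \end{enumerate}
\end{Proposition}

\begin{proof}
We first work over $\QQ$.
Let $U^+\to U^\circ$ be the blow-up of the ideal $(a,q_1,\dots,q_m)$, and let $\E$ be the
invertible ideal that it generates.
On $U^+\times_{U^\circ}\Omega_i$, consider the ideal $(V_i)+\E$.
Where $V_i\neq0$, it is the unit ideal.
Where $W_i\neq0$, we have $V_i=q_i/W_i\in\E$, so it equals $\E$.
By \eqref{eq: factor}, it is therefore invertible outside the preimage of $Z_i$.
By Lemma \ref{lem: gluing}, its blow-up descends to a proper morphism of algebraic spaces $Y_i\to U^+$.

Let $Y^\circ$ be the closure of $\{a\neq0\}$ in $Y_1\times_{U^+}\dots\times_{U^+}Y_m$.
It is integral and proper over $U^\circ$.
Blow-ups and closures commute with flat base change, so \eqref{eq: factor} gives
$$
   Y^\circ\times_U\Omega\,\cong\,D\times_C\Omega .
$$
By Theorem \ref{thm: nagata}, we may embed $Y^\circ$ as a dense open subspace of an integral algebraic
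space $Y$ that is proper over $U$.
Since $Y^\circ$ is already proper over $U^\circ$, it equals $Y\times_UU^\circ$.
Let $\widetilde U\to Y$ be the resolution of Theorem \ref{thm: resolution}.
Then (1) holds because $U$ is smooth where $a\neq0$, (2) holds by functoriality, and (3)
is Proposition \ref{prop: local}.

Property (4) is a standard form of Sard's theorem.
Let $\Lambda'\subset\nu^*T^*U^\flat$ be the set of pairs $(y,\xi)$ with $\xi\neq0$ and $\nu^*\xi=0$ at $y$.
Its image $\Lambda\subset T^*U^\flat$ is the set of critical covectors.
The pull-back of the tautological $1$-form of $T^*U^\flat$ vanishes at every point of $\Lambda'$.
By generic smoothness in characteristic zero, this form vanishes on a dense open subset of $\Lambda$, and so does its
differential, which is the symplectic form.
Hence, $\dim\Lambda\leq u$.

Finally, all the data are of finite type over $\QQ$, so they spread out together with (1)--(3)
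over $\ZZ[1/N!]$ for some $N$.
The critical covectors of the fibers form a constructible subset of the relative cotangent bundle.
Thus, (4) also holds in all fibers after enlarging $N$.
\end{proof}

\section{Maps in general position}
\label{sec: position}

In this section, we map a nodal model to $U$.
We assume that $k$ is algebraically closed, that $p=0$ or $p>N$, and that every node of $\X_0$
has been put in the form \eqref{eq: node}.
We write $X^\circ$ for the smooth locus of $\X_0$.
Let $\sigma\subset\X$ be the disjoint union of the sections $\{a=v=w=0\}$ of
Section \ref{subsec: nodes}, one for each node, and let $J\subset\OO_\X$ be its ideal.
Note that $\sigma$ does not meet $X^\circ$.

\subsection{Bad jets}
Let $M$ and $M'$ be invertible sheaves on $\X$, which will be the pull-backs of $\OO(1,0)$ and $\OO(0,1)$.
A \emph{first datum} is a tuple $(z,a,v,w)$ of $2n+2$ sections of $M$.
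A \emph{second datum} is a tuple $(z',b,s,c,d)$ of sections of the corresponding sheaves
$M'$, $M^{2}\otimes M'$, $M\otimes M'$, $M'$, $M'$.
A pair of data that satisfies \eqref{eq: universal}, and for which $z$ and $z'$ vanish nowhere,
defines a morphism $\X\to U$.

Let $\J_1\to X^\circ$ be the bundle of $1$-jets of first data on $X^\circ$, and let $\J_1^\flat\subset\J_1$ be the open
subset where $z\neq0$ and $(a,v,w)\neq0$.
Each of these two tuples has $n+1$ entries, so the complement of $\J_1^\flat$ has codimension $n+1$.
Let $\J\to\J_1^\flat$ parametrize in addition the $1$-jets of second data that satisfy
\eqref{eq: universal} to first order.
The equation is linear in the second datum, and on $\J_1^\flat$ one of its coefficients $a,v_i^3,w_i^3$ is a unit.
Thus, $\J$ is a vector bundle over $\J_1^\flat$.

A point of $\J$ over $x\in X^\circ$ with $z'\neq0$ determines a point $y\in U^\flat_k$
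and a linear map $\lambda:T_xX^\circ\to T_yU^\flat_k$.

\begin{Definition}
 The set $\Bad\subset\J$ consists of the jets with $z'=0$, and of those for which
 $\xi\circ\lambda=0$ for some critical covector $\xi$ of $\nu$ at $y$.
\end{Definition}

If a jet is not bad, then $\lambda$ is \emph{transverse} to $\nu$: for every
$\tilde y\in\nu^{-1}(y)$, the images of $\lambda$ and of $d\nu_{\tilde y}$ span $T_yU^\flat_k$.

\begin{Lemma}
 \label{lem: bad}
 The constructible set $\Bad$ has codimension at least $n+1$ in $\J$.
\end{Lemma}

\begin{proof}
The condition $z'=0$ has codimension $n+1$.
Now fix $x$.
The pairs $(y,\lambda)$ form a smooth variety of dimension $(n+1)u$.
By Proposition \ref{prop: universal}(4), the critical covectors up to scaling form a family of dimension at most $u-1$.
For each of them, the maps $\lambda$ with $\xi\circ\lambda=0$ form a vector space of dimension $n(u-1)$.
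Hence, the bad pairs $(y,\lambda)$ have codimension at least $n+1$.

After trivializing $M$ and $M'$ near $x$, the part of the fiber $\J_x$ where $z'\neq0$ is the space of
$1$-jets at $x$ of maps to $\widehat U\times_UU^\flat_k$.
Since $\widehat U\to U$ is smooth, this space is smooth over the variety of pairs $(y,\lambda)$.
The claim follows.
\end{proof}

\subsection{Construction of the map}
The cubic terms in \eqref{eq: universal} now come into play. They absorb the error that we make when
approximating the coordinates of \eqref{eq: node} by global sections.

\begin{Proposition}
 \label{prop: map}
 There exist $M$, $M'$, and data defining a morphism $g:\X\to U$ such that
 \begin{enumerate}
  \item the morphism $g$ maps $X^\circ$ to $U_k^\flat$, transversally to $\nu$, and
  \item at every node $x$, for suitable generators of $M$ and $M'$, we have in $\OO_{\X,x}$
   $$
      J=(a,v,w),\qquad b\equiv a+2\tau \mod J^2,\qquad s\equiv1\mod J^2,
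   $$
   where $\tau\in\pi\OO_K$ is the constant in \eqref{eq: node}.
 \end{enumerate}
\end{Proposition}

\begin{proof}
Fix a very ample invertible sheaf $H$ on $\X$ and a generator of $H$ at each node.
Put $r:=4m+3$.

\smallskip
\emph{Step 1: the first datum.}
The subscheme defined by $J^r$ is finite over $\OO_K$.
Its coordinate ring is thus a product of Henselian local rings, one for each node.
In particular, the coordinates of \eqref{eq: node} define functions $a^0,v^0,w^0$ on it.
Choose $M:=H^{j}$ with $j$ so large that $H^1(\X,J^r\otimes M)=0$ and that $J^r\otimes H^{j-1}$ is globally generated.
Then there are first data with
$$
   z\equiv(1,0,\dots,0),\qquad (a,v,w)\equiv(a^0,v^0,w^0)\mod J^r .
$$
Their restrictions to $\X_0$ form an affine space $B_1$ over $k$.
By the choice of $j$, the sections of $J^r\otimes M$ generate the $1$-jets of $M$ at all points of $X^\circ$.
Hence, the evaluation map $B_1\times X^\circ\to\J_1$ is smooth and surjective.

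Recall that $\dim X^\circ=n$.
The preimage of $\J_1\setminus\J_1^\flat$ in $B_1\times X^\circ$ has codimension $n+1$,
so it does not dominate $B_1$.
Next, pull back $\J$ and $\Bad$ along the evaluation map, apply Lemma \ref{lem: bad},
and restrict to a general fiber over $B_1$.
We find that a general member of $B_1$ defines a section $\beta:X^\circ\to\J_1^\flat$, such that
\begin{equation}
 \label{eq: codim}
   \mbox{$\beta^{*}\Bad$ has codimension at least $n+1$ in the vector bundle $\beta^*\J$.}
\end{equation}
We fix a first datum $(z,a,v,w)$ on $\X$ that restricts to such a member.

\smallskip
\emph{Step 2: a solution at the nodes.}
Let $x$ be a node.
By Nakayama's lemma, $a,v,w$ generate $J$ in $\OO_{\X,x}$.
Moreover, \eqref{eq: node} gives
$$
   a(a+2\tau)+\sum_i v_iw_i\,\in\,J^r .
$$
Consider a monomial of degree $r=4m+3$ in $a,v,w$.
If it is divisible by no $v_i^3$ and no $w_i^3$, then its degree in $(v,w)$ is at most $4m$, so it is
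divisible by $a^3$.
Thus, there are $f,c_i,d_i\in\OO_{\X,x}$ with
\begin{equation}
 \label{eq: local solution}
   a\,(a+2\tau+a^2f)+\sum_i\bigl(v_iw_i+c_iv_i^3+d_iw_i^3\bigr)\,=\,0 .
\end{equation}
This is a solution of \eqref{eq: universal} in $\OO_{\X,x}$ with $s=1$ and $b=a+2\tau+a^2f$.

\smallskip
\emph{Step 3: the second datum.}
Let $\mathcal F$ be the kernel of the homomorphism of coherent sheaves
\begin{align*}
  \OO_\X^{\,n+1}\oplus M^2\oplus M\oplus\OO_\X^{\,m}\oplus\OO_\X^{\,m}&\,\to\,M^3,\\
  (z',b,s,c,d)&\,\mapsto\,ab+\sum_i\bigl(s\,v_iw_i+c_iv_i^3+d_iw_i^3\bigr).
\end{align*}
The second data that satisfy \eqref{eq: universal} are the global sections of $\mathcal F\otimes M'$.
The homomorphism is surjective near $X^\circ$, because $(a,v,w)\neq0$ there.
Hence, $\mathcal F$ is locally free near $X^\circ$, and $\beta^*\J$ is the bundle of $1$-jets of
$(\mathcal F\otimes M')|_{X^\circ}$.
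Condition \eqref{eq: codim} can be checked locally on $X^\circ$, where $M'$ is trivial,
so it holds for all $M'$ at once.

Choose $M':=H^{j'}$ with $j'$ so large that $H^1(\X,J^2\mathcal F\otimes M')=0$ and that
$J^2\mathcal F\otimes H^{j'-1}$ is globally generated.
The solutions \eqref{eq: local solution}, together with $z'=(1,0,\dots,0)$, define a section of
$(\mathcal F/J^2\mathcal F)\otimes M'$.
It lifts to $\mathcal F\otimes M'$, and the restrictions of its lifts to $\X_0$ form an affine space $B_2$ over $k$.
As in Step 1, the evaluation map $B_2\times X^\circ\to\beta^*\J$ is smooth and surjective.
By \eqref{eq: codim}, a general member of $B_2$ has no bad jet on $X^\circ$.
We fix a lift that restricts to such a member.

The tuples $z$ and $z'$ now vanish nowhere on $\X_0$, and by properness they vanish nowhere on $\X$.
So our data define a morphism $g:\X\to U$.
It satisfies (1) since it has no bad jets, and (2) by Step 2.
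\end{proof}

\section{The smooth model}
\label{sec: main}

We are now ready to establish the main result, with $N$ as in Proposition \ref{prop: universal}.

\subsection{Proof of Theorem \ref{thm: main}}
Since $k$ is perfect, the strict Henselization of $\OO_K$ has algebraically closed residue field.
A model over the strict Henselization with $\sqrt\pi$ adjoined is of finite presentation, so it descends to $K'(\sqrt\pi)$ for some
finite unramified extension $K'/K$.
We may thus assume that $k$ is algebraically closed, and we replace $K$ by $K(\sqrt\pi)$.
We may also assume that $\X_0$ has at least one node.
Then we are in the situation of Section \ref{sec: position}.
Let $g$ be as in Proposition \ref{prop: map}, and set
$$
   \X''\,:=\,\X\times_U\widetilde U .
$$
This algebraic space is proper over $\X$.
We claim that it is smooth over $\OO_K$ at every closed point $y$ of its special fiber.
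Let $x\in\X_0$ be the image of $y$.

\smallskip
\emph{Case (I): $x\in X^\circ$.}
Near $y$, the space $\X''$ is the preimage of the diagonal of $U^\flat$ in $\X\times_S\widetilde U$.
The latter space is smooth over $\OO_K$ at $y$, of relative dimension $n+u$.
The preimage is cut out by $u$ functions.
By Proposition \ref{prop: map}(1), their differentials on the special fiber are linearly independent at $y$.
Hence, $\X''$ is smooth over $\OO_K$ at $y$.

\smallskip
\emph{Case (II): $x$ is a node.}
Let $A$ be the completion of $\OO_{\X,x}$, and let $R$ be the completion of $\OO_K$.
The generators of $M$ and $M'$ lift $g$ to a morphism $\Spec A\to\widehat U$.
At the closed point we have $s=1$ and $v=w=0$.
By Hensel's lemma, we can solve \eqref{eq: y} in $A$, so this morphism lifts further to $\Omega$.
By Proposition \ref{prop: universal}(2), we obtain
\begin{equation}
 \label{eq: pullback}
   \X''\times_\X\Spec A\,\cong\,\widetilde D\times_C\Spec A,
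\end{equation}
where $\Spec A\to C$ is given by the elements $a,b,V,W$ of $A$.

Let us determine this morphism.
By Proposition \ref{prop: map}(2) and \eqref{eq: factor}, the ideal $JA$ is generated by $a,V,W$.
Since $A/JA=R$, the homomorphism $R[[a,V,W]]\to A$ is surjective.
Again by Proposition \ref{prop: map}(2), there is a power series $h\in(a,V,W)^2$ such that
$$
   G\,:=\,b-a-2\tau-h
$$
vanishes in $A$. Thus, $A$ is a quotient of
$$
   A'\,:=\,R[[a,b,V,W]]\big/\bigl(ab+\textstyle\sum_i V_iW_i,\ G\bigr).
$$
Eliminating $b$, we write $A'$ as a hypersurface in $R[[a,V,W]]$.
Its equation modulo $\pi$ has the leading form $a^2+\sum V_iW_i$, which is irreducible.
Hence, $A'$ is flat over $R$ and $A'/\pi A'$ is a domain.
It follows that $A'$ is a domain of dimension $n+1=\dim A$, and so $A'=A$.

Now \eqref{eq: pullback} shows that the completed local ring of $\X''$ at $y$ is the quotient by $G$ of the
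completed local ring of $\widetilde D\times_S\Spec R$ at a $k$-point $y'$ over the vertex of $C$.
The functions $a,V,W$ vanish at $y'$, so $h$ vanishes to second order there.
Also, $\tau\equiv0\mod\pi$.
Therefore, on the special fiber,
$$
   dG\,=\,d(b-a)\quad\mbox{ at }y',
$$
and this is non-zero by Proposition \ref{prop: universal}(3).
Hence, the completed local ring of $\X''$ at $y$ is a power series ring over $R$ in $n$ variables.
This proves the claim.

\smallskip
The non-smooth locus of $\X''\to\Spec\OO_K$ is proper over $\OO_K$ and misses the special fiber, so it is empty.

It remains to prove birationality.
The fiber $\X_0$ is connected and normal, hence integral.
At a node, $s$ is a unit and $a$ belongs to a minimal set of generators of the maximal ideal of $\X_0$.
Thus, the open subset $\{as\neq0\}$ is dense in both fibers of $\X$.
By Proposition \ref{prop: universal}(1), the morphism $\X''\to\X$ is an isomorphism over it.
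Let $\X'$ be the connected component of $\X''$ that contains this open subset.
It is regular and connected, hence irreducible, so its generic fiber is birational to $X$.
Its special fiber is smooth, and it is connected by Zariski's connectedness theorem.
It is therefore irreducible and birational to $\X_0$.
\qed

\subsection{Families over a disc}
Let us apply Theorem \ref{thm: main} to the ring $\CC\{t\}$ of convergent power series.
An algebraic space that is smooth and proper over this ring defines a smooth and proper family of
Moishezon manifolds over a small disc, and we obtain the following.

\begin{Corollary}
 \label{cor: disc}
 Let $\X\to\Delta$ be a flat projective family of varieties of even dimension, smooth outside the origin,
 whose central fiber has only nodes.
 After the base change $t\mapsto t^2$ and shrinking $\Delta$, there is a modification $\X'\to\X$
 such that $\X'\to\Delta$ is a smooth and proper family of Moishezon manifolds, and
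 such that $\X'_t\to\X_t$ is bimeromorphic for all $t\in\Delta$.
 \qed
\end{Corollary}

\begin{Example}
 A nodal cubic hypersurface is rational, by projection from a node.
 Hence, in every even dimension there is a rational Moishezon manifold that deforms to manifolds
 bimeromorphic to smooth cubic hypersurfaces, along any given smoothing of a nodal cubic.
\end{Example}

\begin{Remark}
 Two limitations of the method should be pointed out.
 \begin{enumerate}
  \item We leave the category of schemes when we prefer the branch $V_i=0$ of the irreducible divisor $q_i=0$.
   For $n\geq4$, this affects the generic fiber.
   We do not know whether Theorem \ref{thm: main} holds with a projective generic fiber.
  \item The integer $N$ comes from spreading out a resolution of singularities, and we have not computed it.
 \end{enumerate}
\end{Remark}

\section{Odd dimensions}
\label{sec: odd}

In this last section, we show that the parity assumption in Theorem \ref{thm: main} is needed.
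The argument combines the Picard--Lefschetz formula with the classical computation of the period of a vanishing cycle.

\begin{Proposition}
 \label{prop: odd}
 Let $\X\to\Delta$ be as in Theorem \ref{thm: criterion}, with $n$ odd.
 Then the monodromy on $H^n(\X_t,\QQ)$ has infinite order, and no finite base change of $\X$ is bimeromorphic over
 the base to a smooth and proper family.
\end{Proposition}

\begin{proof}
The hypotheses are stable under finite base change, so it suffices to treat $\X$ itself.
Let $\omega$ be a section of $\omega_{\X/\Delta}$ that is non-zero at the node $x_0$.
Near a node $x$, the family is given by $z_0^2+\dots+z_n^2=\gamma_x(t)$, where $\gamma_x$ vanishes to some order $r_x\geq1$.
Let $\delta_x$ be the vanishing cycle.
The monodromy $T$ on $H_n(\X_t,\QQ)$ is unipotent, and it satisfies
$$
   (T-1)(c)\,=\,\pm\sum_x r_x\,\langle c,\delta_x\rangle\,\delta_x .
$$
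If $(T-1)(c)=0$, then pairing with $c$ gives $\sum r_x\langle c,\delta_x\rangle^2=0$, so $c$ is orthogonal to all $\delta_x$.
By Poincar\'e duality, the image of $T-1$ is therefore the span of the $\delta_x$.
In particular, $\delta_{x_0}=(T-1)(c)$ for some class $c$.

Near $x_0$, write $\omega$ as a function $\phi$ times the residue of
$dz_0\wedge\dots\wedge dz_n/(\sum z_j^2-\gamma_{x_0})$.
Rescaling the $z_j$ by $\sqrt{\gamma_{x_0}}$, we find
$$
   \int_{\delta_{x_0}}\omega\,=\,\gamma_{x_0}(t)^{(n-1)/2}\,\bigl(\mu\,\phi(x_0)+o(1)\bigr)
$$
with a constant $\mu\neq0$.
This is non-zero for small $t\neq0$.
Hence, $T\neq1$, so $T$ has infinite order. Moreover, the period $\int_c\omega$ is not single-valued.

Suppose now that $\X$ is bimeromorphic over $\Delta$ to a smooth and proper family $\X'$.
Choose a manifold $\mathcal Y$ with modifications $\mathcal Y\to\X$ and $\mathcal Y\to\X'$.
After shrinking $\Delta$, the manifold $\mathcal Y$ is smooth over $\Delta\setminus\{0\}$, and both morphisms are
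bimeromorphic on the fibers over it.
There, the pull-back of $\omega$ to $\mathcal Y$ descends to a relative holomorphic $n$-form $\omega'$ on $\X'$.
Lift $c$ to $\mathcal Y_t$ by the Gysin map, and let $c'$ be its image in $H_n(\X'_t,\QQ)$.
Then $\int_c\omega=\int_{c'}\omega'$.
The right-hand side is single-valued, because $\X'\to\Delta$ has trivial monodromy.
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: criterion}]
If $n$ is even, then the monodromy is a product of commuting reflections, which gives (2),
and Corollary \ref{cor: disc} gives (3).
If $n$ is odd, then (2) and (3) both fail by Proposition \ref{prop: odd}.
\end{proof}

\end{document}
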